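\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\A{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{dfn}[lem]{Definition}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Explicit $T$-numbers in self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mahler's classification, $T$-numbers, iterated function systems, Cantor set.}
\subjclass[2020]{11J82, 11J68, 28A80.}

\begin{abstract}
Let $w_n(\xi)$, $n\ge1$, be Mahler's exponents of a real number $\xi$. One calls $\xi$ a $T$-number when all of them are finite and $w_n(\xi)/n$ is unbounded. Schmidt proved in 1968, by an ineffective argument, that such numbers exist. We give explicit examples. More precisely, we write down a set $\A$ of positive integers, made of pieces of arithmetic progressions, such that $\sum_{a\in\A}\lambda^a$ is a $T$-number for every real algebraic $\lambda$ with $0<|\lambda|<1$. For rational $\lambda$, the growth of the exponents can be prescribed up to a constant factor, provided that it is at least $n^5$. As applications, we show that every non-trivial self-similar subset of $\R$ with algebraic parameters contains $T$-numbers, and that the triadic Cantor set contains $T$-numbers and $U_m$-numbers for every $m$.
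\end{abstract}

\maketitle

\section{Introduction}

Mahler's classification \cite{Ma32} sorts the transcendental numbers according to how small an integer polynomial can be at them. For $\xi\in\R$ and $n\ge1$, let $w_n(\xi)$ be the supremum of the real numbers $w$ such that
$$
0<|P(\xi)|\le H(P)^{-w}
$$
for infinitely many $P\in\Z[X]$ of degree at most $n$. Here $H(P)$ is the largest modulus of a coefficient of $P$. A transcendental number $\xi$ is an \emph{$S$-number} if $w_n(\xi)/n$ is bounded, and a \emph{$U_m$-number} if $m$ is the least index with $w_m(\xi)=\infty$. In the remaining case it is a \emph{$T$-number}, and its \emph{type} is
$$
\limsup_{n\to\infty}\frac{\log w_n(\xi)}{\log n}.
$$
A general reference is Bugeaud's book \cite{Bu04}.

Three questions of increasing precision can be asked about these classes.
\begin{itemize}
\item {\bf Existence}: almost every real number is an $S$-number, the $U_1$-numbers are the Liouville numbers, and LeVeque \cite{LeV} found $U_m$-numbers for every $m$. Whether there are any $T$-numbers was unknown for thirty-six years, until the work of Schmidt \cite{Sch68}.

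\smallskip
\item {\bf Explicit examples}: the number $e$ is an $S$-number, and LeVeque's numbers are given by simple formulas. Schmidt's proof, on the other hand, is a nested interval construction which depends on an ineffective generalization of Roth's theorem, and it yields no explicit $T$-number (see the introduction of \cite{Oo}). As far as we know, none has been given since.

\smallskip
\item {\bf Numbers with missing digits}: Mahler \cite{Ma84} proposed to study the Diophantine properties of the elements of the triadic Cantor set $K$. Almost all of them, for the Cantor measure, are $S$-numbers \cite{KLW,Kr}. By Levesley, Salp \& Velani \cite{LSV} and Bugeaud \cite{Bu08}, the exponent $w_1$ takes every value in $[1,\infty]$ on $K$. We know of no earlier proof that $K$ contains a $T$-number, or a $U_m$-number with $m\ge2$.
\end{itemize}

This paper answers the second and the third question. The reference result on the first one is the following.

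\begin{theoremalph}[Schmidt \cite{Sch68,Sch71}]\label{tA}
For every $\tau\in[3,\infty]$, there exist $T$-numbers of type $\tau$.
\end{theoremalph}

Schmidt's method was refined by R.~C.~Baker \cite{Ba} in order to prescribe the exponents; see also \cite[Chapter 7]{Bu04}. For Laurent series over a finite field, Ooto \cite{Oo} obtained explicit $T$-numbers. His construction uses the counterexamples to Roth's theorem provided by the Frobenius map, which have no real counterpart.

All our examples are built on one sequence of degrees.

\begin{dfn}\label{defm}
For even $k\ge2$, put $m_k=k$. For odd $k\ge1$, let $m_k$ be the exponent of $2$ in $k+1$. Thus
$$
(m_k)_{k\ge1}=(1,2,2,4,1,6,3,8,1,10,2,12,\ldots).
$$
Given integers $L_k\ge2$ $(k\ge1)$, we always write $N_1=1$ and $N_{k+1}=L_kN_k$.
\end{dfn}

Every positive integer occurs infinitely often in $(m_k)$, and $m_k\le k\le 2^{k-1}\le N_k$. We start with the simplest example.

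\begin{thm}\label{t1}
Take $L_k=2m_k^6$. Then
$$
\xi_0=\sum_{k=1}^{\infty}\ \sum_{j=1}^{L_k-1}\binom{1/m_k}{j}\,2^{-jN_k}
$$
is a $T$-number. There is an absolute constant $C$ such that $C^{-1}n^5\le w_n(\xi_0)\le Cn^5$ for all $n\ge1$.
\end{thm}

To reach Cantor sets, the binomial coefficients have to be replaced by the digits $0$ and $1$. For $m\ge1$, write
\begin{equation}\label{defb}
(1-m^2x)^{-1/m}=1+\sum_{j\ge1}b_j(m)x^j,\qquad b_j(m)=\frac{m^j}{j!}\prod_{i=0}^{j-1}(im+1).
\end{equation}
The $b_j(m)$ are integers, and $1\le b_j(m)\le m^{2j}$ (see Section \ref{heights}).

\begin{dfn}\label{defA}
Let $m\ge1$, $L\ge2$ and $N\ge1$ be integers, and put $\ell=\lfloor Nm^{-2L}+\sqrt N\rfloor$. We denote by $\A(m,L,N)$ the set of integers $a$ with $N<a<LN$ and $N\nmid a$ which lie in at least one of the progressions
\begin{equation}\label{prog}
jN+(\ell+i)\Z,\qquad 1\le j<L,\quad 1\le i\le b_j(m).
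\end{equation}
\end{dfn}

\begin{dfn}\label{defg}
A \emph{rate} is a non-decreasing function $\psi:\N\to\N\cup\{\infty\}$ such that $\psi(n)\ge n^5$ for all $n\ge1$. Given a rate $\psi$, take $L_k=1+\min\{m_k\psi(m_k),\lfloor\sqrt k\rfloor\}$, and set
$$
\A_\psi=\bigcup_{k\ge1}\A(m_k,L_k,N_k),\qquad g_\psi(z)=\sum_{a\in\A_\psi}z^a.
$$
\end{dfn}

Our main result describes the values of $g_\psi$ at real algebraic points.

\begin{thm}\label{t2}
Let $\psi$ be a rate, and let $\lambda$ be a real algebraic number of degree $d$ with $0<|\lambda|<1$. Then $g_\psi(\lambda)$ is transcendental, and there is a constant $C$, depending only on $\lambda$, such that for all $n\ge1$,
$$
w_n\big(g_\psi(\lambda)\big)\le C\psi(n)\qquad\text{and}\qquad w_{dn}\big(g_\psi(\lambda)\big)\ge C^{-1}\psi(n).
$$
In particular, $g_\psi(\lambda)$ is a $T$-number whenever $\psi$ takes only finite values.
\end{thm}

\begin{cor}\label{c1}
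The triadic Cantor set contains $T$-numbers of every type $\tau\in[5,\infty]$, and $U_m$-numbers for every $m\ge1$. They can be taken of the form $2g_\psi(1/3)$.
\end{cor}

Some remarks on these statements and on their proofs are in order.
\begin{itemize}
\smallskip\item The starting point is the mechanism used by Seuret and Wang \cite{SW} to study recurrence in iterated function systems (IFS). A long periodic block in the coding of a point brings it close to a periodic point, and a limit point is built by imposing such blocks at successive scales. Since periodic points have small height, they deduce results on rational approximation in $K$ and, for continued fractions, on quadratic approximation.

\smallskip\item In an affine IFS, the periodic points lie in the field of the coefficients, so one periodic word gives no approximant of higher degree. The new step is to \emph{superpose} many periodic words. In the relevant range, the progressions \eqref{prog} meet only at the multiples of $N$, and there they pile up to the Taylor coefficients of the algebraic function \eqref{defb}. Subtracting this function leaves only the digits $0$ and $1$.

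\smallskip\item As in Schmidt's construction, the approximants are translates of algebraic numbers, and each degree recurs infinitely often. The difference is that we translate roots of numbers very close to $1$, for which Thue's method is effective. Roth's theorem and its generalizations are not needed.

\smallskip\item The exponents are determined only up to a constant factor, and our examples do not cover the types in $[3,5)$ reached by Theorem \ref{tA}.

\smallskip\item Corollary \ref{c1} depends on the arithmetic of $K$, and not only on its geometry: almost every translate of $K$ contains no $T$-number and no $U_m$-number (Remark \ref{translate}).
\end{itemize}

\medskip
In Section \ref{s2} we collect the arithmetic tools and reduce both theorems to a single criterion. Section \ref{s3} bounds the exponents from above. Section \ref{s4} bounds them from below and constructs the approximants. Section \ref{s5} deals with self-similar sets and with algebraic numbers near $K$.

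\section{Preliminaries}\label{s2}

\subsection{Exponents and heights}\label{heights}

For an algebraic number $\gamma$, let $H(\gamma)$ be the height of its minimal polynomial over $\Z$, and let $h(\gamma)$ be its absolute logarithmic Weil height. Koksma's exponent $w_n^*(\xi)$ is the supremum of the $w$ such that $0<|\xi-\gamma|\le H(\gamma)^{-w-1}$ for infinitely many algebraic $\gamma$ of degree at most $n$. For every transcendental real $\xi$, one has \cite[Chapter 3]{Bu04}
\begin{equation}\label{wirsing}
w_n(\xi)\ge n\qquad\text{and}\qquad w_n^*(\xi)\le w_n(\xi)\le w_n^*(\xi)+n-1.
\end{equation}

The following facts can be found in \cite[Chapter 3]{Wa}. For non-zero algebraic numbers $\beta,\gamma$ and $r\in\Z$,
$$
h(\gamma^r)=|r|h(\gamma),\qquad h(\beta\gamma)\le h(\beta)+h(\gamma),\qquad h(\beta\pm\gamma)\le h(\beta)+h(\gamma)+\log2.
$$
The \emph{length} $\|P\|$ of a polynomial is the sum of the moduli of its coefficients. For non-zero $P\in\Z[X,Y]$,
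\begin{equation}\label{hP}
h\big(P(\beta,\gamma)\big)\le\log\|P\|+(\deg_XP)\,h(\beta)+(\deg_YP)\,h(\gamma).
\end{equation}
If $\gamma\ne0$ has degree $n$, then Liouville's inequality reads $\log|\gamma|\ge-nh(\gamma)$, and
\begin{equation}\label{Hh}
|\log H(\gamma)-nh(\gamma)|\le n.
\end{equation}

We use Siegel's lemma in the following form \cite[Lemma 2.9.1]{BG}. A system of $M$ homogeneous linear equations in $U>M$ unknowns, with integer coefficients of modulus at most $A\ge1$, has a non-zero integer solution with entries of modulus at most $(UA)^{M/(U-M)}$.

Finally, the numbers $m^{2j}\binom{\pm1/m}{j}$ are integers. Indeed, if the prime $p$ does not divide $m$, then $\pm1/m$ is a $p$-adic integer, and so is the binomial coefficient. If $p$ divides $m$, then $m^j/j!$ is a $p$-adic integer. The bound $b_j(m)\le m^{2j}$ follows from $im+1\le(i+1)m$.

\subsection{Roots of numbers close to 1}

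Such roots are known to admit good effective measures of approximation. The subject goes back to Thue, Siegel and Mahler \cite{Ma31}, and irrationality measures that are uniform in the order of the root are due to Bombieri and Mueller \cite{BM}; see also \cite{Bu18}. We need a version for algebraic approximants, with a precise dependence on their degree. We prove it by the classical method, using a Wronskian as in Dyson's work \cite{Dy}.

\begin{pro}\label{thue}
Let $F\subset\R$ be a number field of degree $d$, let $\kappa\ge1$ be an integer, and put $c_0=16\kappa(\kappa+19)(\kappa+20)d^2$. Let $1\le m\le N$ be integers, and let $\theta\in\R$ satisfy
$$
\theta^m\in F,\qquad h(\theta^m)\le\kappa N,\qquad 0<|\theta-1|\le e^{-N/\kappa}.
$$
Let $n\ge1$ be an integer, and let $\eta$ be an algebraic number with $[F(\eta):F]\le n$. If $\eta\ne\theta$, or if $m\ge c_0n$, then
$$
|\theta-\eta|\ge\exp\big(-c_0n\,(N+nh(\eta))\big).
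$$
\end{pro}

\begin{proof}
Put $E=4\kappa(\kappa+19)dn$ and $u=\theta^m$. Note that $0<\theta<2$ and $u\ne1$. It is enough to show that
\begin{equation}\label{goal}
|\theta-\eta|\ge\exp\big(-4(\kappa+20)dn\,(N+Eh(\eta))\big).
\end{equation}

If $m<E$, then $m<c_0n$, so $\eta\ne\theta$. The number $\theta-\eta$ has degree at most $dnm$ and height at most $\kappa N/m+h(\eta)+1$. Since $m\le\min\{N,E\}$, Liouville's inequality gives \eqref{goal}.

From now on $m\ge E$. We may assume that $|\theta-\eta|<1/(2\kappa)$. As $\theta\ge1-e^{-1/\kappa}\ge1/(2\kappa)$, we then have $0<|\eta|\le3$. Set
$$
D=4+4\lfloor Eh(\eta)/N\rfloor,\qquad M=3DE/4,\qquad Z=e^{DN},
$$
so that
\begin{equation}\label{DZ}
Eh(\eta)\le DN\le4(N+Eh(\eta))\qquad\text{and}\qquad DE\le2^{mD}\le Z.
\end{equation}

\smallskip
\emph{The auxiliary polynomial.} The integers $mi+j$ with $0\le i<D$ and $0\le j<E$ are distinct and smaller than $mD$. The polynomial $G(z)=\sum_{i,j}a_{ij}z^{mi+j}$ vanishes at $1$ to order at least $M$ when
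$$
\sum_{i,j}a_{ij}\binom{mi+j}{s}=0\qquad(0\le s<M).
$$
By Siegel's lemma, this system has a non-zero integer solution with $|a_{ij}|\le(DE\,2^{mD})^3\le Z^6$. Fix one, and for $s\ge0$ put
$$
P_s(X,Y)=\sum_{i,j}a_{ij}\binom{mi+j}{s}X^iY^j.
$$
Then $\|P_s\|\le Z^8$ and $P_s(z^m,z)=z^sG^{(s)}(z)/s!$.

\smallskip
\emph{Non-vanishing.} We claim that $P_s(u,\eta)\ne0$ for some $s\le DE/2$. Write $G_j(z)=\sum_ia_{ij}z^{mi+j}$. Let $I$ be the set of indices $j$ with $G_j\ne0$, and let $q\le E$ be its cardinality. The polynomials $G_j$, $j\in I$, have no monomial in common, so they are linearly independent. Hence
$$
W(z)=\det\Big(\big(z\tfrac{d}{dz}\big)^\nu G_j(z)\Big)_{0\le\nu<q,\ j\in I},
$$
which is their Wronskian multiplied by a power of $z$, is not zero. Each entry of the column of index $j$ is $z^j$ times a polynomial of degree less than $D$ in $z^m$. Thus $W(z)$ is a power of $z$ times $W_0(z^m)$, where $W_0\ne0$ and $\deg W_0\le q(D-1)$.

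Suppose that a non-trivial linear combination of the $G_j$ vanishes to order $t$ at a point $z_0\ne0$. A column operation shows that $W$ vanishes to order at least $t-q+1$ at $z_0$, and therefore so does $W_0$ at $z_0^m$. We apply this to $G$ at $1$, and to $\widetilde G=\sum_{j\in I}(\eta/\theta)^jG_j$ at $\theta$. Let $s\ge0$ be the exact order of $\widetilde G$ at $\theta$. Since $u\ne1$,
$$
(M-q+1)+(s-q+1)\le q(D-1).
$$
This gives $s\le E(D+1)-M\le DE/2$. As $P_s(u,\eta)=\theta^s\widetilde G^{(s)}(\theta)/s!\ne0$, the claim is proved.

\smallskip
\emph{Conclusion.} The number $P_s(u,\eta)$ has degree at most $dn$. By \eqref{hP} and \eqref{DZ}, its height is at most $(\kappa+9)DN$. Hence
\begin{equation}\label{low}
|P_s(u,\eta)|\ge Z^{-(\kappa+9)dn}.
\end{equation}
The polynomial $P_s(z^m,z)$ vanishes at $1$ to order at least $M-s\ge DE/4$, and its modulus on the circle $|z-1|=1$ is at most $Z^82^{mD}\le Z^9$. By Schwarz's lemma,
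$$
|P_s(u,\theta)|\le Z^9|\theta-1|^{DE/4}\le Z^{9-E/(4\kappa)}\le\tfrac12Z^{-(\kappa+9)dn}.
$$
Moreover, since $|u|\le2^m$ and $E3^E\le16^m\le Z$,
$$
|P_s(u,\eta)-P_s(u,\theta)|\le Z^8\cdot2^{mD}\cdot E3^E\,|\theta-\eta|\le Z^{10}|\theta-\eta|.
$$
Comparing with \eqref{low}, we get $|\theta-\eta|\ge Z^{-(\kappa+20)dn}$. By \eqref{DZ}, this implies \eqref{goal}.
\end{proof}

The exact degree of our roots is given by the next lemma.

\begin{lem}\label{degree}
Let $\lambda$ be a real algebraic number with $0<|\lambda|<1$, and fix $m\ge1$. For all large $N$, the positive number $(1-m^2\lambda^N)^{-1/m}$ has degree $m$ over $F=\Q(\lambda)$.
\end{lem}

\begin{proof}
By Capelli's theorem \cite[Chapter VI, Theorem 9.1]{La}, the polynomial $Y^m-a$ is irreducible over $F$ unless $a$ is a $p$-th power in $F$ for a prime $p\mid m$, or $4\mid m$ and $-a/4$ is a fourth power in $F$. The second case cannot occur for $a=1-m^2\lambda^N>0$, because $F$ is real. So we fix a prime $p\mid m$, and show that $1-m^2\lambda^N=v^p$ has a solution $v\in F$ for only finitely many $N$.

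Let $\zeta$ be a primitive $p$-th root of unity. Let $\Sigma$ be a finite set of places of $F(\zeta)$, containing the infinite ones, such that $m$, $\lambda$ and $1-\zeta$ are $\Sigma$-units. Then $v$ is a $\Sigma$-integer, and $\prod_{i=0}^{p-1}(1-\zeta^iv)=m^2\lambda^N$ shows that every factor is a $\Sigma$-unit. Now
$$
\frac{1-\zeta v}{1-\zeta}+\frac{-\zeta(1-v)}{1-\zeta}=1,
$$
and the equation $x+y=1$ has finitely many solutions in $\Sigma$-units \cite[Chapter 5]{BG}. This leaves finitely many values of $v$, hence of $N$.
\end{proof}

\subsection{Reduction to a criterion}

We say that a sequence of integers $L_k\ge2$ is \emph{adapted} to the rate $\psi$ if $L_k\to\infty$ along the even indices and if, for each $m\ge1$,
\begin{equation}\label{adapted}
m\psi(m)\le\liminf_{k\to\infty,\ m_k=m}L_k\le\limsup_{k\to\infty,\ m_k=m}L_k\le2m\psi(m).
\end{equation}
The sequence in Theorem \ref{t1} is adapted to $\psi(n)=n^5$, and the one in Definition \ref{defg} is adapted to $\psi$. Theorems \ref{t1} and \ref{t2} will both be derived from the following statement.

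\begin{thm}\label{crit}
Let $(L_k)$ be adapted to a rate $\psi$. Let $\xi\in\R$, let $F\subset\R$ be a number field of degree $d$, and let $\kappa\ge1$ be an integer. Assume that for all large $k$ there is a real number $\alpha_k=\rho_k+\theta_k$ such that:
\begin{enumerate}
\item[(H1)] $\rho_k$ and $\theta_k^{m_k}$ lie in $F$, and $\max\{h(\rho_k),h(\theta_k^{m_k})\}\le\kappa N_k$;
\item[(H2)] $0<|\theta_k-1|\le e^{-N_k/\kappa}$;
\item[(H3)] $e^{-\kappa N_{k+1}}\le|\xi-\alpha_k|\le e^{-N_{k+1}/\kappa}$.
\end{enumerate}
Then $\xi$ is transcendental, and there is an integer $C=C(d,\kappa)$ such that for all $n\ge1$,
$$
w_n(\xi)\le C\psi(Cn)\qquad\text{and}\qquad w_{dn}(\xi)\ge C^{-1}\psi(n).
$$
The upper bound improves to $w_n(\xi)\le C\psi(n)$ under the additional assumption:
\begin{enumerate}
\item[(H4)] for each $m$, one has $[F(\theta_k):F]=m$ for all but finitely many $k$ with $m_k=m$.
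\end{enumerate}
\end{thm}

The two parities play different roles. The odd indices supply good approximants of each fixed degree. The even indices supply approximants of large degree, which keep the other algebraic numbers away from $\xi$.

\section{Upper bound for the exponents}\label{s3}

We work under the assumptions (H1)--(H3) of Theorem \ref{crit}. Put
$$
c_1=(\kappa+2)c_0,\qquad c_2=2\kappa c_1.
$$
The constants $c_3,c_4$ below also depend only on $d$ and $\kappa$.

\begin{lem}\label{sep}
Let $k$ be such that {\rm(H1)} and {\rm(H2)} hold, and let $\gamma$ be algebraic of degree at most $n$. If $\gamma\ne\alpha_k$, or if $m_k\ge c_1n$, then
$$
|\gamma-\alpha_k|\ge\exp\big(-c_1n^2(h(\gamma)+N_k)\big).
$$
In particular, $\gamma=\alpha_k$ forces $m_k<c_1n$.
\end{lem}

\begin{proof}
Apply Proposition \ref{thue} to $\theta_k$ and $\eta=\gamma-\rho_k$, noting that $h(\eta)\le h(\gamma)+(\kappa+1)N_k$.
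\end{proof}

We also have to check that the approximants of odd index do not have an unexpectedly small height.

\begin{lem}\label{height}
There is a constant $c_3$ such that $N_k\le c_3h(\alpha_k)$ for all large odd $k$.
\end{lem}

\begin{proof}
Fix an integer $\nu\ge1$, and let $k$ be odd and large in terms of $\nu$. Suppose that $\gamma$ has degree at most $\nu$ and satisfies
\begin{equation}\label{near}
|\gamma-\alpha_{k-1}|\le3e^{-N_k/\kappa}.
\end{equation}
Since $m_{k-1}=k-1\ge c_1\nu$, Lemma \ref{sep} gives $N_k/\kappa-\log3\le c_1\nu^2(h(\gamma)+N_{k-1})$. The ratio $N_{k-1}/N_k=1/L_{k-1}$ tends to $0$, so
\begin{equation}\label{hlow}
h(\gamma)\ge N_k/(c_2\nu^2).
\end{equation}

By (H2) and (H3), both $\alpha_k$ and $\rho_k+1$ satisfy \eqref{near}. Put $\mu=2\kappa c_2d^2$. If $m_k\le\mu$, we conclude by \eqref{hlow} with $\gamma=\alpha_k$ and $\nu=d\mu$. If $m_k>\mu$, we use \eqref{hlow} with $\gamma=\rho_k+1$ and $\nu=d$, and obtain
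$$
h(\alpha_k)\ge h(\rho_k+1)-h(\theta_k)-2\log2\ge\frac{N_k}{c_2d^2}-\frac{\kappa N_k}{\mu}-2\log2=\frac{N_k}{2c_2d^2}-2\log2.
$$
The lemma follows.
\end{proof}

Now fix $n\ge1$. Choose $k_0=k_0(n)$ so large that the following hold for all $k\ge k_0$:
\begin{itemize}
\item (H1)--(H3) are satisfied, and $e^{N_{k+1}/(2\kappa)}\ge2$;
\item if $k$ is even, then $m_k\ge c_1n$ and $L_k\ge2c_2n^2$;
\item if $k$ is odd, then $N_k\le c_3h(\alpha_k)$;
\item if $m_k<c_1n$, then $L_k\le2m_k\psi(m_k)$ and, when (H4) is assumed, $[F(\theta_k):F]=m_k$.
\end{itemize}
The last requirement can be met because it involves only finitely many values of $m_k$.

Let $\gamma$ be algebraic of degree exactly $n$, and consider the condition
\begin{equation}\label{suit}
c_2n^2(h(\gamma)+N_k)\le N_{k+1}.
\end{equation}
It holds for all large even $k$. If $k\ge k_0$ satisfies \eqref{suit} and $\gamma\ne\alpha_k$, then Lemma \ref{sep} and (H3) give
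$$
|\gamma-\alpha_k|\ge\exp\big(-c_1n^2(h(\gamma)+N_k)\big)\ge e^{-N_{k+1}/(2\kappa)}\ge2|\xi-\alpha_k|,
$$
and therefore
\begin{equation}\label{far}
|\xi-\gamma|\ge\tfrac12\exp\big(-c_1n^2(h(\gamma)+N_k)\big).
\end{equation}
For even $k\ge k_0$, the condition $\gamma\ne\alpha_k$ is automatic by Lemma \ref{sep}. Hence $\xi\ne\gamma$. Since $n$ and $\gamma$ are arbitrary, $\xi$ is transcendental.

It remains to choose $k$ well. This is a gap argument of a familiar kind (compare \cite{LeV,Oo}). Assume that $h(\gamma)>N_{k_0+2}$, and let $k$ be the \emph{least} index $\ge k_0$ satisfying \eqref{suit}. Then $k\ge k_0+2$, and \eqref{suit} fails at $k-1$ and at $k-2$. If \eqref{suit} fails at an index $i$ with $L_i\ge2c_2n^2$, then
$$
c_2n^2h(\gamma)>N_{i+1}-c_2n^2N_i\ge N_{i+1}/2.
$$
If $L_{k-1}\ge2c_2n^2$, we use this with $i=k-1$. Otherwise $k-1$ is odd, so we may use it with $i=k-2$, and $N_k<2c_2n^2N_{k-1}$. In both cases,
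\begin{equation}\label{Nk}
N_k\le4c_2^2n^4h(\gamma).
\end{equation}

\smallskip
{\bf (a) When $\gamma\ne\alpha_k$:} by \eqref{far} and \eqref{Nk},
$$
-\log|\xi-\gamma|\le6c_1c_2^2\,n^5\cdot nh(\gamma).
$$

{\bf (b) When $\gamma=\alpha_k$:} Lemma \ref{sep} gives $m_k<c_1n$, so $k$ is odd. By (H3) and the choice of $k_0$,
$$
-\log|\xi-\gamma|\le\kappa L_kN_k\le2\kappa c_1c_3\,\psi(m_k)\cdot nh(\gamma).
$$
Here $\psi(m_k)\le\psi(c_1n)$. Under (H4) we have $m_k=[F(\gamma):F]\le n$, so that $\psi(m_k)\le\psi(n)$.

\smallskip
Since $h(\gamma)\ge2$, \eqref{Hh} gives $nh(\gamma)\le2\log H(\gamma)$. Recall that $\psi(n)\ge n^5$. We have shown that all but finitely many $\gamma$ of degree $n$ satisfy
\begin{equation}\label{measure}
-\log|\xi-\gamma|\le c_4\,\psi(c_1n)\log H(\gamma),
\end{equation}
and that $\psi(c_1n)$ can be replaced by $\psi(n)$ under (H4). As $\psi$ is non-decreasing, the same bound holds for the smaller degrees. Thus $w_n^*(\xi)\le c_4\psi(c_1n)$, and $w_n^*(\xi)\le c_4\psi(n)$ under (H4). By \eqref{wirsing}, the upper bounds in Theorem \ref{crit} follow.

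\section{Lower bound for the exponents and construction of the approximants}\label{s4}

\subsection{End of the proof of Theorem \ref{crit}}

Fix $n\ge1$, and let $k$ run through the infinitely many large indices with $m_k=n$. The number $\alpha_k$ has degree at most $dn$, and $h(\alpha_k)\le(2\kappa+1)N_k$. By \eqref{Hh}, $\log H(\alpha_k)\le(2\kappa+2)dnN_k$. So (H3) gives
$$
-\log|\xi-\alpha_k|\ge\frac{L_kN_k}{\kappa}\ge\frac{L_k}{\kappa(2\kappa+2)dn}\,\log H(\alpha_k).
$$
The $\alpha_k$ tend to $\xi$ and differ from $\xi$, so they take infinitely many values. By \eqref{wirsing} and \eqref{adapted},
$$
2w_{dn}(\xi)\ge w_{dn}^*(\xi)+1\ge\frac{\psi(n)}{\kappa(2\kappa+2)d}.
$$
This includes the case $\psi(n)=\infty$, and completes the proof of Theorem \ref{crit}. \qed

\subsection{Proof of Theorem \ref{t1}}

Write $x_k=2^{-N_k}$, so that $x_{k+1}=x_k^{L_k}\le x_k/2$, and put
$$
\theta_k=(1+x_k)^{1/m_k},\qquad\sigma_k=\sum_{j=1}^{L_k-1}\binom{1/m_k}{j}x_k^j,\qquad\rho_k=\sigma_1+\cdots+\sigma_{k-1}-1.
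$$
We have $x_k/(2m_k)\le\theta_k-1\le x_k$. Since $L_k$ is even, $-1\le\binom{1/m_k}{L_k}\le0$, and Taylor's formula with Lagrange's remainder gives
$$
0\le\sigma_k-(\theta_k-1)\le x_{k+1}.
$$
In particular, $x_k/(2k)\le\sigma_k\le2x_k$. With $\alpha_k=\rho_k+\theta_k$, we have
$$
\xi_0-\alpha_k=\sigma_k-(\theta_k-1)+\sum_{i>k}\sigma_i,\qquad\text{whence}\qquad\frac{x_{k+1}}{2k+2}\le\xi_0-\alpha_k\le5x_{k+1}.
$$
The rational numbers $\rho_k$ are bounded, and the denominator of $\rho_k$ divides $2^{N_k}\prod_{i<k}m_i^{2L_i}$. Hence $h(\rho_k)\le N_k\log2+O(k^8)$. Also, $h(\theta_k^{m_k})=\log(2^{N_k}+1)$. Since $N_k\ge2^{k-1}$, (H1)--(H3) hold for large $k$ with $F=\Q$ and $\kappa=2$. Theorem \ref{crit} with $\psi(n)=n^5$ gives the result. \qed

\begin{rem}
Every threshold in this proof can be computed. By \eqref{measure}, there are a computable constant $C$ and a computable function $H_0$ such that $|\xi_0-\gamma|\ge H(\gamma)^{-Cn^5}$ for all $\gamma$ of degree $n$ with $H(\gamma)\ge H_0(n)$.
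\end{rem}

\subsection{Superposition of periodic words}

In this subsection, $m$, $L$, $N$ and $\ell$ are as in Definition \ref{defA}. We write $b_j=b_j(m)$ and $B=m^{2L}$, so that $b_j\le B$ for $j\le L$, and we assume that
\begin{equation}\label{large}
\sqrt N\ge10LB^2.
\end{equation}
We first show that the progressions \eqref{prog} have no unwanted intersections.

\begin{lem}\label{disjoint}
Let $a\in[0,2LN]$ be of the form $a=jN+t(\ell+i)$, with $1\le j<L$, $1\le i\le b_j$ and $t\in\Z\setminus\{0\}$. Then $a$ determines the triple $(i,j,t)$, and $\dist(a,N\Z)\ge\sqrt N/2$.
\end{lem}

\begin{proof}
Write $\ell+i=N/B+\sqrt N+\delta_i$, where $0<\delta_i\le B$. Since $|a-jN|\le2LN$, we have $|t|\le2LB$. Now
$$
a=(jB+t)\frac NB+t\sqrt N+t\delta_i,
$$
and \eqref{large} gives
$$
|t\delta_i|\le2LB^2\le\frac{\sqrt N}{5},\qquad|t\sqrt N+t\delta_i|\le3LB\sqrt N\le\frac3{10}\cdot\frac NB.
$$
So $(jB+t)N/B$ is the multiple of $N/B$ nearest to $a$, and $t\sqrt N$ is the multiple of $\sqrt N$ nearest to the remainder. Thus $a$ determines $jB+t$ and $t$. It therefore determines $j$, and also $i$ because $t\ne0$. Finally, $N\Z\subset(N/B)\Z$, so $\dist(a,N\Z)\ge|t\sqrt N+t\delta_i|\ge4\sqrt N/5$.
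\end{proof}

The next proposition says that the word coded by $\A(m,L,N)$, whose length is $LN$, is shadowed over its whole length by an algebraic number of height $O(N)$.

\begin{pro}\label{shadow}
Let $\lambda$ be a real algebraic number with $0<|\lambda|<1$. Assume \eqref{large}, and that $N$ exceeds a constant depending only on $\lambda$. Put $\theta=(1-m^2\lambda^N)^{-1/m}$. Then $0<|\theta-1|\le2N|\lambda|^N$, and there is $r\in\Q(\lambda)$ with $h(r)\le(5h(\lambda)+2)N$ such that
\begin{equation}\label{eqshadow}
\bigg|\sum_{a\in\A(m,L,N)}\lambda^a-(r-\theta)-b_L\lambda^{LN}\bigg|\le\frac14|\lambda|^{LN}.
\end{equation}
\end{pro}

\begin{proof}
By \eqref{large}, $m^2\le m^2B\le N$. So $m^2|\lambda|^N\le1/2$ when $N$ is large, and the bound on $\theta-1$ follows from \eqref{defb}.

Let $a_{ij}$ be the least element $\ge N$ of $jN+(\ell+i)\Z$, and set
$$
R(z)=1+\sum_{j=1}^{L-1}\sum_{i=1}^{b_j}\frac{z^{a_{ij}}}{1-z^{\ell+i}}=1+\sum_{a\ge N}e_az^a,\qquad r=R(\lambda).
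$$
Each fraction is the generating function of one periodic word, and $e_a$ counts the pairs $(i,j)$ whose progression contains $a$. In particular, $0\le e_a\le LB\le N$.

\smallskip
\emph{The height.} The polynomial $Q(z)=\prod_{i=1}^B(1-z^{\ell+i})$ has degree at most $N+B\sqrt N+B^2\le2N$, and $Q(\lambda)\ne0$. Since $a_{ij}<N+\ell+i$, the product $QR$ is an integer polynomial of degree at most $3N$. Both $Q$ and $QR$ have length at most $LB\,2^B\le e^N$. By \eqref{hP},
$$
h(r)\le h\big((QR)(\lambda)\big)+h\big(Q(\lambda)\big)\le(5h(\lambda)+2)N.
$$

\emph{The digits.} By Lemma \ref{disjoint}, for $N\le a<LN+\sqrt N/2$,
$$
e_a=\begin{cases}b_j&\text{if }a=jN\text{ with }1\le j<L,\\1&\text{if }a\in\A(m,L,N),\\0&\text{otherwise.}\end{cases}
$$
Subtracting the series \eqref{defb} at $x=\lambda^N$ cancels the terms of the first kind, and leaves
$$
r-\theta=\sum_{a\in\A(m,L,N)}\lambda^a-b_L\lambda^{LN}+\sum_{a\ge LN+\sqrt N/2}e_a\lambda^a-\sum_{j>L}b_j\lambda^{jN}.
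$$
The last two sums have total modulus at most
$$
|\lambda|^{LN}\bigg(\frac{N|\lambda|^{\sqrt N/2}}{1-|\lambda|}+2N|\lambda|^N\bigg),
$$
where we used $b_j\le m^{2j}$ and $m^2B\le N$. The bracket depends only on $\lambda$ and $N$, and tends to $0$ as $N\to\infty$. This proves \eqref{eqshadow}.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

Let $(L_k)$ be as in Definition \ref{defg}. We have
$$
10L_km_k^{4L_k}\le10(1+\sqrt k)\,k^{4+4\sqrt k}=2^{o(k)},
$$
whereas $N_k\ge2^{k-1}$. So for large $k$, the triple $(m_k,L_k,N_k)$ satisfies \eqref{large}, and Proposition \ref{shadow} provides numbers $\theta_k$ and $r_k$. We apply Theorem \ref{crit} with $F=\Q(\lambda)$ and
$$
\xi=-g_\psi(\lambda),\qquad\rho_k=-r_k-\sum_{a\in\A_\psi,\ a<N_k}\lambda^a,\qquad\alpha_k=\rho_k+\theta_k.
$$

By \eqref{hP} and Proposition \ref{shadow},
$$
h(\rho_k)\le(6h(\lambda)+4)N_k,\qquad h(\theta_k^{m_k})\le(h(\lambda)+1)N_k,\qquad0<|\theta_k-1|\le2N_k|\lambda|^{N_k}.
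$$
Next,
$$
\alpha_k-\xi=\bigg(\sum_{a\in\A(m_k,L_k,N_k)}\lambda^a-(r_k-\theta_k)\bigg)+\sum_{a\in\A_\psi,\ a>N_{k+1}}\lambda^a.
$$
By Lemma \ref{disjoint} at the level $k+1$, every exponent in the last sum is at least $N_{k+1}+\sqrt{N_{k+1}}/2$. For large $k$, this sum therefore has modulus at most $|\lambda|^{N_{k+1}}/4$. Since $1\le b_{L_k}(m_k)\le N_k$, we deduce from \eqref{eqshadow} that
$$
\tfrac12|\lambda|^{N_{k+1}}\le|\xi-\alpha_k|\le2N_k|\lambda|^{N_{k+1}}.
$$
Hence (H1)--(H3) hold for large $k$, with an integer $\kappa$ depending only on $\lambda$. Assumption (H4) is Lemma \ref{degree}. As $\xi$ and $-\xi$ have the same exponents, Theorem \ref{t2} follows. \qed

\section{Applications}\label{s5}

The coefficients of $g_\psi$ are $0$ and $1$, so they can be read as a coding in any IFS containing two maps with the same ratio.

\subsection{Mahler's classification in the triadic Cantor set}\label{rates}

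Let $\lambda$ be as in Theorem \ref{t2}. That theorem gives the following.
\begin{itemize}
\item If $\psi(n)=\lceil n^\tau\rceil$ with $5\le\tau<\infty$, then $g_\psi(\lambda)$ is a $T$-number of type $\tau$.
\item If $\psi(n)=2^nn^5$, then $g_\psi(\lambda)$ is a $T$-number of infinite type.
\item If $\lambda$ is rational, $\psi(n)=n^5$ for $n<m$ and $\psi(n)=\infty$ for $n\ge m$, then $g_\psi(\lambda)$ is a $U_m$-number.
\end{itemize}
The ternary digits of $2g_\psi(1/3)$ are $0$ and $2$, and multiplication by $2$ does not change the exponents. This proves Corollary \ref{c1}.

\subsection{Self-similar sets with algebraic parameters}

\begin{thm}\label{selfsim}
Let $J\subset\R$ be the attractor of a finite family of maps $x\mapsto\lambda_ix+t_i$, where the $\lambda_i$ and the $t_i$ are real algebraic numbers and $0<|\lambda_i|<1$. If $J$ is not a single point, then it contains $T$-numbers of every type $\tau\in[5,\infty]$. If moreover all the $\lambda_i$ and $t_i$ are rational, then $J$ contains $U_m$-numbers for every $m\ge1$.
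\end{thm}

No separation condition is required. Both assertions apply to every set defined by allowing at least two digits in an integer base.

\begin{proof}
Two maps $\phi,\chi$ of the family have different fixed points, so they do not commute. The maps $\phi\circ\chi$ and $\chi\circ\phi$ are then distinct and have the same ratio, so their fixed points differ. Hence their second iterates can be written as
$$
x\mapsto\lambda x+t\qquad\text{and}\qquad x\mapsto\lambda x+t+t',
$$
with $\lambda,t,t'$ algebraic, $0<\lambda<1$ and $t'\ne0$. The attractor of these two maps is contained in $J$, and for every rate $\psi$ it contains the point
$$
\xi'=\frac{t}{1-\lambda}+t'\xi,\qquad\text{where }\xi=g_\psi(\lambda).
$$

Let $\nu=[\Q(\lambda,t,t'):\Q]$. If $\gamma$ has degree at most $n$, then $\gamma'=t/(1-\lambda)+t'\gamma$ has degree at most $\nu\deg\gamma$, and $h(\gamma')\le h(\gamma)+O(1)$. By \eqref{Hh}, $\log H(\gamma')\le\nu\log H(\gamma)+O(n)$. Therefore
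$$
w_n^*(\xi)+1\le\nu\big(w_{\nu n}^*(\xi')+1\big),
$$
and \eqref{wirsing} gives $w_n(\xi)\le(2\nu+1)w_{\nu n}(\xi')$. The same holds with $\xi$ and $\xi'$ exchanged. So if $\xi$ is a $T$-number, then $\xi'$ is a $T$-number of the same type. If the parameters are rational, then $\nu=1$, and $\xi'$ is a $U_m$-number whenever $\xi$ is. We conclude with the rates of Section \ref{rates}.
\end{proof}

\subsection{Algebraic numbers close to the triadic Cantor set}

Mahler \cite{Ma84} also asked whether $K$ contains an irrational algebraic number, and the answer is expected to be negative. We do not decide this question. However, one block of our construction shows that it cannot be settled by an inequality of Liouville type, $\dist(\alpha,K)\ge cH(\alpha)^{-C}$, in any degree.

\begin{thm}\label{close}
For every $m\ge2$, there are a constant $c>0$ and infinitely many real algebraic numbers $\alpha$ of degree $m$ such that
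$$
\dist(\alpha,K)\le H(\alpha)^{-c\log\log H(\alpha)}.
$$
\end{thm}

\begin{proof}
Let $N$ be large, and take $L=\lfloor\log N/(10\log m)\rfloor$. Then $B\le N^{1/5}$, so \eqref{large} holds. Apply Proposition \ref{shadow} with $\lambda=1/3$, and put $\alpha=2(r-\theta)$. By Lemma \ref{degree}, $\alpha$ has degree $m$, and $\log H(\alpha)=O_m(N)$ by \eqref{Hh}. The point $y=2\sum_{a\in\A(m,L,N)}3^{-a}$ lies in $K\cap[0,3^{-N}]$, and \eqref{eqshadow} gives
$$
|\alpha-y|\le N3^{-LN}\le e^{-c'N\log N}
$$
for some $c'>0$ depending only on $m$. As $N\to\infty$, the numbers $\alpha$ are non-zero and tend to $0$, so $H(\alpha)\to\infty$. The result follows.
\end{proof}

\begin{rem}\label{translate}
A typical translate of $K$ behaves quite differently. Put $s=\log2/\log3$. There are $O_n(H^n)$ algebraic numbers $\gamma$ of degree at most $n$ with $H(\gamma)=H$. For each of them, the set of $t\in\R$ with $\dist(\gamma,K+t)\le H^{-w}$ has Lebesgue measure $O(H^{-w(1-s)})$. By the Borel--Cantelli lemma, for almost every $t$, all $\xi\in K+t$ satisfy
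$$
w_n^*(\xi)+1\le\frac{n+1}{1-s}\qquad\text{for all }n\ge1.
$$
By \eqref{wirsing}, every transcendental point of such a translate is an $S$-number. So the algebraicity assumption cannot be removed from Theorem \ref{selfsim}.
\end{rem}

\end{document}
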